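\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Hitting times and Lieb--Thirring inequalities\\
for positivity preserving semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T\ge0$ be a self-adjoint operator with a positivity preserving semigroup.
We show that a bound $\Phi(E_1)\le\int F(x,V(x))\,dm$ for the lowest eigenvalue
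$-E_1$ of $T-V$, valid for all $V$, implies the same bound for
$\sum_j\Phi(E_j)$ up to a constant factor. Here $\Phi$ is any non-decreasing
left-continuous function and $F$ satisfies only an upper scaling condition.
This removes the loss of exponent from the Frank--Lieb--Seiringer theorem and
extends it to the critical case. If $F$ is linear and $T$ is a local operator
on an interval or a tree, the factor equals $1$. As a consequence we find the
best constants in the critical Hardy--Lieb--Thirring inequalities of Ekholm
and Frank.
\end{abstract}

\section{Introduction}

We study the question whether an estimate for the lowest eigenvalue of a
Schr\"odinger operator forces the same estimate for the sum over all its
negative eigenvalues. Let $T\ge0$ be a self-adjoint operator on $L^2(M,m)$
such that $e^{-tT}$ preserves positivity. For instance $-T$ may generate a
symmetric Markov process. For $V\ge0$ let $-E_1(V)\le-E_2(V)\le\dots$ be the
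negative eigenvalues of $T-V$. An inequality
\begin{equation}\label{one}
\Phi(E_1(V))\le\int_M F(x,V(x))\,m(dx)\qquad\text{for all }V\ge0
\end{equation}
is a Sobolev type inequality written in dual form, and it is often easy to
check. Our main result (Theorem \ref{main}) says that \eqref{one} implies the
Lieb--Thirring inequality
\begin{equation}\label{all}
\sum_{j\ge1}\Phi(E_j(V))\le 256\,e^{8p}\int_M F(x,V(x))\,m(dx),
\end{equation}
provided $F(x,gv)\le g^pF(x,v)$ for $g\ge1$. No growth condition is imposed on
the non-decreasing function $\Phi$, and nothing is assumed about the geometry
of $M$ or the heat kernel of $T$. Without positivity of the semigroup the
implication is false (Example \ref{nopos}).

More can be said in the critical case, when $F$ is linear in $v$. The natural
setting is then that of processes which hit points, so that the resolvent
kernel $u^\lambda(x,y)$ is finite on the diagonal. For local operators on
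intervals and trees we prove that
\begin{equation}\label{sharp}
\sum_{j\ge1}\Phi(E_j(V))\le\int_M
\Big[\sup_{\lambda>0}\Phi(\lambda)u^\lambda(x,x)\Big]V(x)\,m(dx),
\end{equation}
and the weight in brackets is the best one even for a single eigenvalue
(Theorem \ref{tree}). For example, if $T=-\frac{d^2}{dx^2}-\frac1{4x^2}$ on
$(0,\infty)$ and $0\le a<1$, then
\begin{equation}\label{EFineq}
\sum_{j\ge1}E_j(V)^{(1-a)/2}\le\Big[\sup_{r>0}r^{1-a}I_0(r)K_0(r)\Big]
\int_0^\infty V(x)x^a\,dx,
\end{equation}
with the optimal constant. On general state spaces \eqref{sharp} may fail, but
it holds after averaging over an exponentially distributed coupling constant,
and without averaging it holds with the factor $3.6$ (Theorem \ref{mean}).

We start from the tool with which Grzywny and Ryznar \cite{GR} estimated
hitting times for one-dimensional L\'evy processes. It consists of the two
classical identities
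\begin{equation}\label{key}
\E^xe^{-\lambda T_y}=\frac{u^\lambda(x,y)}{u^\lambda(y,y)},\qquad
G^\lambda_{\{y\}^c}(x,z)=u^\lambda(x,z)-
\frac{u^\lambda(x,y)u^\lambda(y,z)}{u^\lambda(y,y)},
\end{equation}
where $T_y$ is the hitting time of $y$ and $G^\lambda_{\{y\}^c}$ is the Green
function of the process killed at $y$. In \cite{GR} they turn information on
the single function $\lambda\mapsto u^\lambda(0,0)$ into estimates of hitting
times, with no regularity of the jumps required. We read them in the opposite
direction. The normalized resolvent kernel is a Laplace transform, so it
decreases in $\lambda$ at every pair of points. This prevents one portion of
$V$ from being used to produce bound states at many different energies. When
points are polar we replace $T_y$ by the time at which $\int_0^sV(X_r)\,dr$
reaches a given level. The increments in $\lambda$ of its Laplace transform
add up to at most one, and this is what permits the summation in \eqref{all}.

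The comparison of one bound state with all of them goes back to Lieb and
Thirring \cite{LT}; see the monograph \cite{FLW}. Li and Yau \cite{LY} deduced
the Cwikel--Lieb--Rozenblum bound from the Sobolev inequality by estimating
the heat trace of $V^{-1}T$, and Levin and Solomyak \cite{LS} extended their
proof to Markov generators. Bounds which assume instead a pointwise estimate
of the heat kernel can be found in \cite{Lieb,RS}. The closest predecessor of
\eqref{all} is the theorem of Frank, Lieb and Seiringer \cite{FLS}. For
$\Phi(\lambda)=c\lambda^\gamma$ and $F(x,v)=v^p$ with $p>1$ they derive from
\eqref{one} the weak type bound
$$\sup_{\lambda>0}\ \lambda^\gamma\,\#\{j:E_j(V)>\lambda\}
\le C\int V^p\,dm .$$
This yields bounds for $\sum_jE_j^{\gamma+\eps}$ by $\int V^{p+\eps}dm$, but
only for $\eps>0$. For Markov semigroups, pure powers and $p>1$ the loss can
be avoided, because the corresponding Sobolev inequalities improve themselves
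\cite{BCLS}. As far as we know, it has remained open whether it can be avoided
in general, and whether any such principle holds at $p=1$. Theorem \ref{main}
answers both questions. For pure powers our constant is much larger than the
one obtained in \cite{FLS} for the weak type bound.

The critical case $p=1$ has been treated one operator at a time. For
$-d^2/dx^2$ on $\R$ it was settled by Weidl \cite{W}, twenty years after
\cite{LT}. Hundertmark, Lieb and Thomas \cite{HLT} found the sharp constant by
a majorization argument, which was carried over to operator-valued potentials
in \cite{HLW} and to Jacobi matrices in \cite{HS}. These proofs use the
explicit exponential form of the free resolvent. Our proof of \eqref{sharp}
follows their scheme, with \eqref{key} in place of that formula. Ekholm and
Frank \cite{EF} proved \eqref{EFineq} with a larger constant and left the best
one undetermined. Critical inequalities on metric trees are due to Ekholm,
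Frank and Kova\v{r}\'{\i}k \cite{EFK}. Recently the one bound state constant
was shown to be optimal for $-d^2/dx^2$ on $\R$ also for $1/2<\gamma<3/2$
\cite{ReS,OAI}. Those results concern the free operator and $p>1$, and we do
not use them.

Section 2 fixes the notation and lists the auxiliary facts. Section 3 treats
processes which hit points and contains the sharp inequalities. In Section 4
we estimate the traces of time changed semigroups. Section 5 contains the
proof of \eqref{all} and some of its consequences.

\section{Preliminaries}

The letter $c$ stands for a positive constant whose value is unimportant. All
sets and functions are assumed to be measurable. We fix a $\sigma$-finite
measure space $(M,m)$ such that the real space $L^2(m)$ is separable, and a
self-adjoint operator $T\ge0$ on $L^2(m)$ with the closed form $(\cE,\cD)$. We
write
$$\cE_\lambda(f,h)=\cE(f,h)+\lambda\int fh\,dm,\qquad
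\cE_\lambda(f)=\cE_\lambda(f,f),\qquad\lambda>0.$$
Except in Example \ref{nopos}, we assume that $e^{-tT}$ preserves positivity.
By the Beurling--Deny criterion \cite[Section 1.3]{D} this is equivalent to
positivity preservation by all $(T+\lambda)^{-1}$, $\lambda>0$, and also to
\begin{equation}\label{BD}
|f|\in\cD\quad\text{and}\quad\cE(|f|)\le\cE(f),\qquad f\in\cD .
\end{equation}
In particular $\cE_\lambda(f_+,f_-)\le0$. We do not require $e^{-tT}$ to be a
contraction on $L^\infty$.

Let $V$ be a function $M\to[0,\infty)$, which we identify with the measure
$V\,dm$. We define $E_j(V)\in[0,\infty]$ as the supremum of those $\lambda>0$
for which there is a $j$-dimensional subspace $W\subset\cD$ with
\begin{equation}\label{minmax}
\cE_\lambda(f)<\int f^2\,dV,\qquad f\in W\setminus\{0\},
\end{equation}
where $\sup\emptyset=0$. If the form sum $T-V$ exists and has discrete
negative spectrum, then by the min-max principle the non-zero numbers
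$-E_j(V)$ are its negative eigenvalues, repeated according to multiplicity.
Observe that for $\lambda>0$ we have $E_1(V)\le\lambda$ if and only if
$\int f^2dV\le\cE_\lambda(f)$ for all $f\in\cD$.

By $\Phi$ we always denote a non-decreasing left-continuous function
$[0,\infty]\to[0,\infty]$ which is finite on $(0,\infty)$ and satisfies
$\Phi(0)=0$. The choice $\Phi=\one_{(0,\infty]}$ counts the eigenvalues.

For a non-negative trace class operator $A$ let $s_1(A)\ge s_2(A)\ge\dots$ be
its eigenvalues, completed by zeros. The next lemma collects the inequalities
of Ky Fan, Klein and Lidskii.

\begin{lem}[\cite{B,C,S}]\label{matrix}
Let $A,A'$ be non-negative trace class operators.
\begin{itemize}
\item[(a)] The sum $s_1(A)+\dots+s_n(A)$ is a convex function of $A$.
\item[(b)] If $A,A'$ are positive definite matrices and $\varphi$ is convex
and differentiable on $(0,\infty)$, then
$\tr\varphi(A)-\tr\varphi(A')\ge\tr[\varphi'(A')(A-A')]$.
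\item[(c)] $\sum_j|s_j(A)-s_j(A')|\le\tr|A-A'|$.
\end{itemize}
\end{lem}

We shall use twice the following differential inequality, familiar from the
work of Nash \cite{N}.

\begin{lem}\label{ode}
Let $a,b,p>0$ and let $y$ be positive, non-increasing and differentiable on
$(0,\infty)$. Suppose that $-y'\ge b^{-1}(y/a)^{1/p}y$ whenever $y\ge a$. Then
$$y(t)\le a\max\{1,(bp/t)^p\},\qquad t>0.$$
\end{lem}
\begin{proof}
If $y(t)>a$, then on $(0,t]$ the positive function $(y/a)^{-1/p}$ has
derivative at least $1/(bp)$. Hence $(y(t)/a)^{-1/p}\ge t/(bp)$.
\end{proof}

\section{Processes which hit points}

In this section we work under the following assumption.

\medskip\noindent{\it Property} \textbf{(P)}. Every $f\in\cD$ has a
distinguished version, defined at all points, and the version of $|f|$ is the
absolute value of the version of $f$. The evaluations $f\mapsto f(x)$,
$x\in M$, are linearly independent bounded linear functionals on
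$(\cD,\cE_1)$.

\medskip
It holds for Sturm--Liouville operators, for Laplacians on graphs and metric
graphs, and for the L\'evy processes considered in \cite{GR}. Under
\textbf{(P)} the definition \eqref{minmax} makes sense for every measure $V$
on $M$, and in this section we admit such potentials.

\subsection{The normalized resolvent kernel}

Let $u^\lambda(\cdot,y)\in\cD$ be determined by
$\cE_\lambda(u^\lambda(\cdot,y),f)=f(y)$, $f\in\cD$. This is the resolvent
kernel of $T$. It is symmetric, and
$$u^\lambda(y,y)=\sup_{f\ne0}\frac{f(y)^2}{\cE_\lambda(f)}>0$$
is non-increasing in $\lambda$. We put
$$h^\lambda(x,y)=\frac{u^\lambda(x,y)}{u^\lambda(y,y)},\qquad
C^\lambda(x,y)=\frac{u^\lambda(x,y)}{\sqrt{u^\lambda(x,x)u^\lambda(y,y)}},$$
and we define $G^\lambda_{\{y\}^c}$ by the second formula in \eqref{key}. It
is the reproducing kernel of the subspace $\{f\in\cD:f(y)=0\}$. For a Markov
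process $h^\lambda(x,y)=\E^xe^{-\lambda T_y}$, and part (a) of the next lemma
is evident. We give a proof which uses only \eqref{BD}.

\begin{lem}\label{hit}
{\rm(a)} The functions $h^\lambda(x,y)$ and $C^\lambda(x,y)$ are non-negative
and non-increasing in $\lambda$.

{\rm(b)} For a finite set $A\subset M$ the matrix
$(u^\lambda(x,y))_{x,y\in A}$ is positive definite, and the off-diagonal
entries of its inverse are non-positive.
\end{lem}
\begin{proof}
The function $h=h^\lambda(\cdot,y)$ is the only minimizer of $\cE_\lambda$ on
$\{f:f(y)=1\}$. By \eqref{BD} we have $h=|h|$. Let $\lambda'>\lambda$,
$\tilde h=h^{\lambda'}(\cdot,y)$ and $f=(\tilde h-h)_+$. Since $f(y)=0$, we
have $\cE_\lambda(h,f)=\cE_{\lambda'}(\tilde h,f)=0$. Therefore
$$\cE_\lambda(f)\le\cE_\lambda(\tilde h-h,f)
=(\lambda-\lambda')\int\tilde hf\,dm\le0,$$
so $\tilde h\le h$. As $C^\lambda(x,y)^2=h^\lambda(x,y)h^\lambda(y,x)$, this
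proves (a).

The matrix $U$ in (b) is the Gram matrix of linearly independent vectors, and
$$\langle v,U^{-1}v\rangle=\min\{\cE_\lambda(f):f|_A=v\},\qquad v\in\R^A.$$
By \eqref{BD} this quantity does not increase when $v$ is replaced by $|v|$.
It remains to take $v=\one_{\{x\}}-\one_{\{y\}}$.
\end{proof}

Define
\begin{equation}\label{weight}
w(x)=\sup_{\lambda>0}\Phi(\lambda)u^\lambda(x,x).
\end{equation}
The supremum may be taken over rational $\lambda$, so $w$ is measurable. The
potential $V=\delta_x/u^\lambda(x,x)$ has $E_1(V)=\lambda$. Consequently
\begin{equation}\label{optimal}
\text{if }\ \Phi(E_1(V))\le\int\tilde w\,dV\ \text{ for all point masses }V,
\ \text{ then }\ \tilde w\ge w .
\end{equation}

Fix $V$ such that the measure $\mu=wV$ is finite. On the Hilbert space
$(\cD,\cE_\lambda)$ consider the unit vectors
$e^\lambda_x=u^\lambda(\cdot,x)/\sqrt{u^\lambda(x,x)}$ and the operator
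$$L_\lambda=\int_M e^\lambda_x\otimes e^\lambda_x\,\mu(dx).$$
It is non-negative and $\tr L_\lambda=\mu(M)$ for every $\lambda$. The
following is a form of the Birman--Schwinger principle.

\begin{lem}\label{BS}
Let $g,\lambda>0$. If $E_j(gV)>\lambda$, then
$g\,s_j(L_\lambda)\ge\Phi(\lambda)$.
\end{lem}
\begin{proof}
We may assume that $\Phi(\lambda)>0$. By \eqref{minmax} and \eqref{weight},
on a $j$-dimensional subspace we have
$$\Phi(\lambda)\cE_\lambda(f)\le g\,\Phi(\lambda)\int f^2\,dV
\le g\int\frac{f(x)^2}{u^\lambda(x,x)}\,\mu(dx)
=g\,\cE_\lambda(L_\lambda f,f).$$
Now apply the min-max principle.
\end{proof}

If $\mu$ has finitely many atoms $\mu_x$ and no other mass, then $L_\lambda$
has the same non-zero eigenvalues as the matrix
\begin{equation}\label{gram}
A_\lambda=\big(\sqrt{\mu_x}\,C^\lambda(x,y)\sqrt{\mu_y}\big)_{x,y}.
\end{equation}
The general case is reduced to this one as follows.

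\begin{lem}\label{approx}
Given $\lambda,\lambda'>0$, there are finitely supported measures $\mu_n$ such
that the associated operators converge in the trace norm to $L_\lambda$ and
$L_{\lambda'}$, respectively.
\end{lem}
\begin{proof}
The map $x\mapsto e_x=(e^\lambda_x,e^{\lambda'}_x)$ is weakly measurable with
values in a separable Hilbert space, hence measurable. Choose $x_1,x_2,\dots$
such that the vectors $e_{x_i}$ are dense in its range. Let $\pi_n(x)$ be the
first of the points $x_1,\dots,x_n$ which minimizes $\|e_{x_i}-e_x\|$. Then
$e_{\pi_n(x)}\to e_x$ for every $x$. By dominated convergence the measures
$\mu_n=\mu\circ\pi_n^{-1}$ have the required property.
\end{proof}

\subsection{Intervals and trees}

\noindent{\it Property} \textbf{(T)}. The space $M$ is an interval, a metric
tree or the vertex set of a combinatorial tree. Moreover
$G^\lambda_{\{y\}^c}(x,z)=0$ for all $\lambda>0$ whenever $y$ lies on the path
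from $x$ to $z$.

\medskip
In other words, the process cannot get from $x$ to $z$ without hitting $y$.

\begin{rem}\label{local}
Property \textbf{(T)} holds for second order differential operators and for
nearest neighbour operators on such spaces. Indeed, let $y\ne x,z$, let $U$ be
the component of $M\setminus\{y\}$ containing $x$, and let
$G=G^\lambda_{\{y\}^c}(\cdot,z)$. Since $G(y)=0$, locality gives
$f=G\one_U\in\cD$ and $\cE_\lambda(f)=\cE_\lambda(G,f)=f(z)=0$. Thus $G(x)=0$.
\end{rem}

For the free operators on $\R$ and $\mathbb Z$ the next proposition is the
monotonicity lemma of \cite{HLT} and \cite{HS}. The use of an average of
unitarily equivalent matrices comes from \cite{HLW,HS}.

\begin{prop}\label{major}
Assume \textbf{\rm\bf(P)} and \textbf{\rm\bf(T)}. For every $n$ the sum
$S_n(\lambda)=s_1(L_\lambda)+\dots+s_n(L_\lambda)$ is non-increasing in
$\lambda$.
\end{prop}
\begin{proof}
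Let $\lambda<\lambda'$. By Lemmas \ref{approx} and \ref{matrix}(c) we may
assume that $\mu$ has finite support. This support, together with the branch
points of the subtree which it spans, is the vertex set of a finite tree. By
\textbf{(T)} and \eqref{key},
$$C^\lambda(x,z)=C^\lambda(x,y)\,C^\lambda(y,z)$$
if $y$ lies between $x$ and $z$. So $C^\lambda(x,z)$ is the product of the
values of $C^\lambda$ over the edges joining $x$ to $z$, and the same is true
for $C^{\lambda'}$.

By Lemma \ref{hit}(a), for every edge $e=\{x,y\}$ there is $r_e\in[0,1]$ such
that $C^{\lambda'}(x,y)=r_eC^\lambda(x,y)$. Attach to the edges independent
random signs with means $r_e$. Fix a root, and let $\xi_x$ be the product of
the signs on the path from the root to $x$. Then $\E\,\xi_x\xi_z$ is the
product of $r_e$ along the path from $x$ to $z$. Hence
$$A_{\lambda'}=\E\,[\,\Xi A_\lambda\Xi\,],\qquad\Xi={\rm diag}(\xi_x).$$
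The matrices $\Xi$ are orthogonal, so the claim follows from Lemma
\ref{matrix}(a).
\end{proof}

\begin{thm}\label{tree}
Assume \textbf{\rm\bf(P)} and \textbf{\rm\bf(T)}, and let $w$ be given by
\eqref{weight}. For every measure $V$,
$$\sum_{j\ge1}\Phi(E_j(V))\le\int_Mw\,dV .$$
The weight $w$ cannot be decreased at any point.
\end{thm}
\begin{proof}
We may assume that $\mu=wV$ is finite. Let
$\lambda_1\ge\dots\ge\lambda_n>0$ satisfy $\lambda_j<E_j(V)$. By Proposition
\ref{major} we have $S_{j-1}(\lambda_j)\ge S_{j-1}(\lambda_{j-1})$ for
$j\ge2$. With $S_0=0$, Lemma \ref{BS} gives
$$\sum_{j=1}^n\Phi(\lambda_j)\le\sum_{j=1}^n
\big[S_j(\lambda_j)-S_{j-1}(\lambda_j)\big]\le S_n(\lambda_n)\le\mu(M).$$
We let $\lambda_j\uparrow E_j(V)$ and use the left continuity of $\Phi$. The
last assertion is \eqref{optimal}.
\end{proof}

\begin{cor}\label{hardy}
Let $\nu\ge0$, $0\le a<1$, and let $T$ be the Friedrichs extension of
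$-\frac{d^2}{dx^2}+\frac{\nu^2-1/4}{x^2}$ from $C_c^\infty(0,\infty)$. For all
functions $V\ge0$,
$$\sum_{j\ge1}E_j(V)^{(1-a)/2}\le\Big[\sup_{r>0}r^{1-a}I_\nu(r)K_\nu(r)\Big]
\int_0^\infty V(x)x^a\,dx,$$
where $I_\nu,K_\nu$ are the modified Bessel functions. The constant is
optimal.
\end{cor}
\begin{proof}
We have $C_c^\infty(0,\infty)\subset\cD\subset H^1_{loc}(0,\infty)$, which
gives \textbf{(P)}. The resolvent kernel is
$$u^\lambda(x,y)=\sqrt{xy}\,I_\nu(\sqrt\lambda\,x)K_\nu(\sqrt\lambda\,y),
\qquad x\le y.$$
Its positivity gives \eqref{BD} and its product form gives \textbf{(T)}. For
$\Phi(\lambda)=\lambda^{(1-a)/2}$ the substitution $r=\sqrt\lambda\,x$ shows
that $w(x)=x^a\sup_rr^{1-a}I_\nu(r)K_\nu(r)$, so the inequality follows from
Theorem \ref{tree}. Next let $V_n=n\one_{[1,1+1/n]}/u^\lambda(1,1)$. Testing
\eqref{minmax} with the continuous function $u^\lambda(\cdot,1)$ we get
$\liminf_nE_1(V_n)\ge\lambda$. Hence every admissible constant is at least
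$\Phi(\lambda)u^\lambda(1,1)$, for each $\lambda>0$.
\end{proof}

The case $\nu=0$ is \eqref{EFineq}. For $\nu=a=0$ the constant is
approximately $0.533$.

\begin{exmp}
Let $M$ be a locally finite metric tree in which every point lies on an
isometric copy of $\R$, for instance a star with any number $N\ge2$ of
infinite edges. Let $\cE(f)=\int_M|f'|^2dx$ on $H^1(M)$. Restricting $f$ to a
line through $x$ we see that $2\sqrt\lambda f(x)^2\le\cE_\lambda(f)$. By
Remark \ref{local} and Theorem \ref{tree},
$$\sum_{j\ge1}\sqrt{E_j(V)}\le\frac12\int_MV\,dx .$$
So the constant of \cite{HLT} is valid on all these trees, with no symmetry of
$M$ or $V$. For moments of order $\gamma\ge2$ the constant of the line was
obtained on trees by Demirel and Harrell \cite{DH}.
\end{exmp}

\subsection{General state spaces}

Without \textbf{(T)} we compare smooth functions of the eigenvalues instead of
partial sums. Functions of this kind appear in Lieb's path integral method
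\cite{Lieb}. For $z\ge0$ and $s>0$ put
$$\Lambda(s)=\int_s^\infty e^{-g}\,\frac{dg}g,\qquad
\varphi_z(s)=\int_z^\infty\Lambda(r/s)\,dr,\qquad\varphi_z(0)=0 .$$
Then $\varphi_0(s)=s$ and $\varphi_z'(s)=e^{-z/s}$. Thus $\varphi_z$ is convex
and $1$-Lipschitz on $[0,\infty)$.

\begin{prop}\label{smooth}
Assume \textbf{\rm\bf(P)}. For every $z\ge0$ the function
$\lambda\mapsto\tr\varphi_z(L_\lambda)$ is non-increasing.
\end{prop}
\begin{proof}
Let $\lambda<\lambda'$. By Lemmas \ref{approx} and \ref{matrix}(c) it is
enough to consider the matrices \eqref{gram} with all $\mu_x>0$. By Lemma
\ref{matrix}(b),
$$\tr\varphi_z(A_\lambda)-\tr\varphi_z(A_{\lambda'})\ge
\tr\big[\exp(-zA_{\lambda'}^{-1})\,(A_\lambda-A_{\lambda'})\big].$$
The entries of $A_\lambda-A_{\lambda'}$ are non-negative by Lemma
\ref{hit}(a). By Lemma \ref{hit}(b) the off-diagonal entries of
$-zA_{\lambda'}^{-1}$ are non-negative, and so are all entries of its
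exponential. Therefore the right-hand side is non-negative.
\end{proof}

\begin{thm}\label{mean}
Assume \textbf{\rm\bf(P)}. For every measure $V$,
\begin{equation}\label{meanineq}
\int_0^\infty\Big[\frac1g\sum_{j\ge1}\Phi(E_j(gV))\Big]e^{-g}\,dg
\le\int_Mw\,dV
\end{equation}
and
\begin{equation}\label{36}
\sum_{j\ge1}\Phi(E_j(V))\le3.6\int_Mw\,dV .
\end{equation}
\end{thm}
\begin{proof}
Again we may assume that $\mu=wV$ is finite. Take
$0<\lambda_1<\dots<\lambda_n$, and put $z_0=0$, $z_k=\Phi(\lambda_k)$ and
$$\Psi=\sum_{k=1}^n(z_k-z_{k-1})\one_{(\lambda_k,\infty]}.$$
Suppose that $z_k>z_{k-1}$ and write $s=s_j(L_{\lambda_k})$. By Lemma
\ref{BS}, $E_j(gV)>\lambda_k$ is possible only if $s>0$ and $g\ge z_k/s$.
Since $\Lambda$ decreases,
$$(z_k-z_{k-1})\int_0^\infty\one_{\{E_j(gV)>\lambda_k\}}\,e^{-g}\frac{dg}g
\le\varphi_{z_{k-1}}(s)-\varphi_{z_k}(s).$$
We sum over $j$ and $k$. By Proposition \ref{smooth},
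$\tr\varphi_{z_k}(L_{\lambda_{k+1}})\le\tr\varphi_{z_k}(L_{\lambda_k})$, and so
\begin{align*}
\int_0^\infty\sum_j\Psi(E_j(gV))\,e^{-g}\frac{dg}g
&\le\sum_{k=1}^n\big[\tr\varphi_{z_{k-1}}(L_{\lambda_k})
-\tr\varphi_{z_k}(L_{\lambda_k})\big]\\
&\le\tr\varphi_0(L_{\lambda_1})=\mu(M).
\end{align*}
Along dyadic grids $\Psi$ increases to $\Phi$, which proves \eqref{meanineq}.
To get \eqref{36} we apply \eqref{meanineq} to $2V$, keep only $g\ge1/2$, and
note that $\Lambda(1/2)=0.5597\ldots>5/9$.
\end{proof}

\begin{exmp}
Let $-T$ generate a symmetric L\'evy process on $\R$ whose exponent $\psi$
satisfies $\int_0^\infty(1+\psi(\xi))^{-1}d\xi<\infty$. Then
$C_c^\infty(\R)\subset\cD\subset C_0(\R)$, property \textbf{(P)} holds, and
$u^\lambda(x,x)$ does not depend on $x$. With
$\Phi(\lambda)=1/u^\lambda(0,0)$ we get $w=1$, so
$$\sum_{j:\,E_j(V)>0}\Big(\frac1\pi\int_0^\infty
\frac{d\xi}{E_j(V)+\psi(\xi)}\Big)^{-1}\le3.6\,V(\R)$$
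for finite measures $V$, with no further condition on $\psi$. For
$\psi(\xi)=|\xi|^\alpha$, $1<\alpha<2$, the critical inequality is known with
some constant; see \cite{F}. In this case \eqref{meanineq} reads
$$\int_0^\infty\Big[\frac1g\sum_{j\ge1}E_j(gV)^{1-1/\alpha}\Big]e^{-g}\,dg
\le\frac{V(\R)}{\alpha\sin(\pi/\alpha)},$$
with equality for point masses. We do not know whether this constant remains
valid for stable processes without the average.
\end{exmp}

The next example shows that one cycle is enough to destroy Theorem \ref{tree}.

\begin{exmp}
Let $M=\{1,\dots,5\}$, $m=(\eta^2,\eta^2,\eta^2,1,1)$, $0<\eps<1/3$, and write
$|f|^2=f_1^2+f_2^2+f_3^2$. The form
$$\cE(f)=|f|^2-\eps(f_1+f_2+f_3)^2+\eps(f_1+f_2-2f_4)^2+\eps(f_3-f_5)^2$$
belongs to a killed Markov chain on the graph with edges $13,32,24,41,35$.
Minimizing $\cE_\lambda$ over $f_4,f_5$ we get a form on $\R^3$ whose matrix
is the inverse of $(u^\lambda(x,y))_{x,y\le3}$. For
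$\lambda_1=\sqrt2\,\eps\eta^{-2}$, $\lambda_2=\eta^{-1}$ and $\lambda_3=\eta$
these forms converge, as $\eta\to0$, to
$$Q_1=Q_2+\sqrt2\,\eps|f|^2,\quad Q_2=|f|^2-2\eps f_3(f_1+f_2),\quad
Q_3=|f|^2-\eps(f_1+f_2+f_3)^2 .$$
The $j$-th smallest eigenvalue of $Q_j$ equals $1$. Hence
$V=(1+\eps^2)(\delta_1+\delta_2+\delta_3)$ has $E_j(V)\ge\lambda_j$, $j\le3$,
for small $\eta$. Take $\Phi(\lambda)=1/\max_{x\le3}u^\lambda(x,x)$, so that
$\int w\,dV\le3+3\eps^2$. The diagonal entries of $Q_1,Q_2,Q_3$ are
$1+\sqrt2\,\eps$, $1$ and $1-\eps$, respectively, and the other entries are
$O(\eps)$. Therefore
$$\liminf_{\eta\to0}\sum_j\Phi(E_j(V))\ge3+(\sqrt2-1)\eps-O(\eps^2),$$
which exceeds $3+3\eps^2$ if $\eps$ is small.
\end{exmp}

\section{Time changed semigroups}

From now on \textbf{(P)} is not assumed. Following \cite{LY,LS,FLS}, we count
eigenvalues through the heat trace of the operator $V^{-1}(T+\lambda)$,
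conjugated by a positive supersolution. The new step is Proposition
\ref{levels}, in which many values of $\lambda$ are treated at once.

Fix $\delta>0$ and a strictly positive $\rho\in L^2(m)$, and put
$\omega=(T+\delta)^{-1}\rho$. Then $\omega>0$ almost everywhere. Indeed, for
$f=\rho\one_{\{\omega=0\}}$ we have
$\langle f,(T+\delta)^{-1}f\rangle\le\langle f,\omega\rangle=0$, so $f=0$.

In this section $V$ is a function such that $S=\{V>0\}$ has finite positive
measure, and $V,\omega$ are bounded and bounded away from zero on $S$. Let
$\pi=\omega^2V\,m$, a finite measure on $S$. Define a bounded operator
$$J:L^2(m)\to L^2(\pi),\qquad Jh=(h/\omega)|_S .$$
Then $J^*f=V\omega f$, so $J^*$ is injective and $J^*J$ is the multiplication
by $V$. For $\lambda\ge\delta$ the operator $K_\lambda=J(T+\lambda)^{-1}J^*$
is bounded, non-negative and injective. We put
$$B_\lambda=K_\lambda^{-1},\qquad P^\lambda_t=e^{-tB_\lambda},\qquad
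Q_\lambda(f)=\|B_\lambda^{1/2}f\|^2_{L^2(\pi)} .$$

\begin{lem}\label{markov}
For $\delta\le\lambda\le\lambda'$, $t>0$ and $0\le f\in L^2(\pi)$,
$$0\le P^{\lambda'}_tf\le P^\lambda_tf,\qquad P^\lambda_t1\le1 .$$
\end{lem}
\begin{proof}
For $g>0$ let $R^\lambda_g=J(T+\lambda+gV)^{-1}J^*$. The resolvent identity
gives $K_\lambda-R_g^\lambda=gK_\lambda R^\lambda_g$, that is
$R^\lambda_g=(g+B_\lambda)^{-1}$. The form of $T+gV$ satisfies \eqref{BD}, so
$(T+\lambda+gV)^{-1}$ preserves positivity. By the resolvent identity in
$\lambda$ we get $0\le R_g^{\lambda'}f\le R_g^\lambda f$. Moreover
$$(T+\lambda+gV)\omega=\rho+(\lambda-\delta)\omega+gV\omega\ge gJ^*1,$$
whence $gR^\lambda_g1\le J\omega=1$. These properties pass to the strong limit
$P^\lambda_t=\lim_n(\frac ntR^\lambda_{n/t})^n$.
\end{proof}

\begin{rem}
If $-T$ generates a Markov process $X$ and we put $1$ in place of $\omega$,
then
$$P_t^\lambda1(x)=\E^xe^{-\lambda\tau_t},\qquad
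\tau_t=\inf\Big\{s:\int_0^sV(X_r)\,dr>t\Big\}.$$
Thus Lemma \ref{markov} is the counterpart of Lemma \ref{hit}(a), with
$\tau_t$ in the role of $T_y$. This interpretation is not needed in the
proofs.
\end{rem}

Let $p>0$, and let $\sigma$ be a measure on $S$ with $\sigma\le c_0\pi$ for
some $c_0>0$. We call a pair $(\lambda,z)$, where $\lambda\ge\delta$ and
$z>0$, {\it admissible} if for all $g\ge1$ and $A\subset S$,
$$g^p\sigma(A)\le z\quad\Longrightarrow\quad E_1(gV\one_A)\le\lambda .$$

\begin{lem}\label{FK}
Let $(\lambda,z)$ be admissible. If $g\ge1$ and $g^p\sigma(A)\le z$, then
\begin{equation}\label{FKineq}
\int_Af^2\,d\pi\le\frac1g\,Q_\lambda(f)
\end{equation}
for every $f$ in the domain of $Q_\lambda$. Moreover $\tr P^\lambda_t<\infty$
for all $t>0$, and
\begin{equation}\label{count}
\#\{j:E_j(V)>\lambda\}\le e^t\tr P^\lambda_t .
\end{equation}
\end{lem}
\begin{proof}
Let $H=J(T+\lambda)^{-1/2}$, so that $K_\lambda=HH^*$. The inequality
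$E_1(gV\one_A)\le\lambda$ means that $\|\one_AH\|^2\le1/g$. Since
$$\|\one_AK_\lambda^{1/2}\|^2=\|\one_AK_\lambda\one_A\|=\|\one_AH\|^2$$
and $f=K_\lambda^{1/2}B_\lambda^{1/2}f$, we obtain \eqref{FKineq}.

Take $f\in L^2(\pi)$ with $\int|f|\,d\pi=1$, and put $f_t=P^\lambda_tf$ and
$y(t)=\int f_t^2\,d\pi$. By symmetry and Lemma \ref{markov},
$\int|f_t|\,d\pi\le1$. So the set $A=\{|f_t|>y/2\}$ satisfies
$\sigma(A)\le2c_0/y$ and $\int_Af_t^2\,d\pi\ge y/2$. Let $a=2c_0/z$. If
$y\ge a$, we can use \eqref{FKineq} with $g=(y/a)^{1/p}$, which gives
$-y'=2Q_\lambda(f_t)\ge gy$. By Lemma \ref{ode}, $P^\lambda_t$ is bounded from
$L^1(\pi)$ to $L^2(\pi)$. By duality $P^\lambda_{2t}$ has a bounded kernel.
Since $\pi$ is finite and $t$ is arbitrary, all $P_t^\lambda$ are
Hilbert--Schmidt, hence of trace class.

In particular $K_\lambda$ is compact. If $E_j(V)>\lambda$, then by
\eqref{minmax} the operator $H^*H$, and therefore $K_\lambda$, has at least
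$j$ eigenvalues greater than $1$. So $B_\lambda$ has at least $j$ eigenvalues
smaller than $1$, and \eqref{count} follows.
\end{proof}

\begin{prop}\label{levels}
Let $(\lambda_k,z_k)$, $k=1,\dots,n$, be admissible pairs such that
$\lambda_k\le\lambda_{k+1}$ and $z_{k+1}=16z_k$. Then
$$\sum_{k=1}^nz_k\,\#\{j:E_j(V)>\lambda_k\}\le16\,e^{8p}\,\sigma(S).$$
\end{prop}
\begin{proof}
Put $Z_k(t)=\tr P_t^{\lambda_k}$ and $Y(t)=\sum_kz_kZ_k(t)$. By Lemma
\ref{FK} these functions are finite, and so they are smooth and decreasing on
$(0,\infty)$. Fix $t>0$ and $g\ge1$. Let $p_k(x,y)$ be the kernel of
$P^{\lambda_k}_{t/2}$ with respect to $\pi$, and let $p_{n+1}=0$. Consider the
differences
$$d_k=p_k-p_{k+1},\qquad k=1,\dots,n.$$
By Lemma \ref{markov}, almost everywhere $d_k\ge0$ and
$\sum_k\int d_k(x,y)\,\pi(dx)=P^{\lambda_1}_{t/2}1(y)\le1$. Hence the
functions $D_k(x)=\int d_k(x,y)\,\sigma(dy)$ satisfy
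\begin{equation}\label{budget}
\sum_{k=1}^n\int D_k\,d\pi\le\sigma(S).
\end{equation}
Next we put
$$q_k(x)=\int p_k(x,y)^2\,\pi(dy),\qquad
r_k(x)=Q_{\lambda_k}\big(p_k(x,\cdot)\big).$$
Expanding $p_k$ in the eigenfunctions of $B_{\lambda_k}$ we see that
$p_k(x,\cdot)$ is in the domain of $Q_{\lambda_k}$ for almost all $x$, and
that
\begin{equation}\label{traces}
\int q_k\,d\pi=Z_k(t),\qquad\int r_k\,d\pi=-Z_k'(t).
\end{equation}

We claim that for almost every $x$,
\begin{equation}\label{point}
q_k(x)\le8q_{k+1}(x)+\frac2g\,r_k(x)+\frac{4g^p}{z_k}\,D_k(x).
\end{equation}
To see this let $A=\{y:d_k(x,y)>q_k(x)/4\}$.

{\bf Case 1.} Suppose that $g^p\sigma(A)>z_k$. Then
$$D_k(x)\ge\frac14\,q_k(x)\sigma(A)\ge\frac{z_k}{4g^p}\,q_k(x),$$
which gives \eqref{point}.

{\bf Case 2.} Suppose that $g^p\sigma(A)\le z_k$. For $y\notin A$ we have
either $p_k(x,y)\le2p_{k+1}(x,y)$, or $p_k(x,y)\le2d_k(x,y)\le q_k(x)/2$. In
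both situations
$$p_k(x,y)^2\le4p_{k+1}(x,y)^2+\tfrac12\,q_k(x)\,p_k(x,y).$$
We integrate this over $S\setminus A$, using $\int p_k(x,y)\,\pi(dy)\le1$, and
on $A$ we apply \eqref{FKineq}. The result is
$$q_k(x)\le4q_{k+1}(x)+\tfrac12\,q_k(x)+g^{-1}r_k(x),$$
which again gives \eqref{point}.

Now we multiply \eqref{point} by $z_k$, integrate against $\pi$ and sum over
$k$. Since $8z_k=z_{k+1}/2$ and $q_{n+1}=0$, from \eqref{budget} and
\eqref{traces} we get
\begin{equation}\label{diffineq}
\frac12\,Y(t)\le-\frac2g\,Y'(t)+4g^p\sigma(S),\qquad t>0,\ g\ge1 .
\end{equation}
Let $a>16\sigma(S)$. If $Y(t)\ge a$, we may take $g=(Y(t)/a)^{1/p}$. The last
term in \eqref{diffineq} is then at most $Y(t)/4$, so $-Y'(t)\ge gY(t)/8$.
Lemma \ref{ode} with $b=8$ yields $Y(8p)\le a$. Thus $Y(8p)\le16\sigma(S)$,
and it remains to use \eqref{count} with $t=8p$.
\end{proof}

\section{Sums of eigenvalues}

We say that a jointly measurable function $F:M\times[0,\infty)\to[0,\infty]$
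satisfies the {\it upper scaling condition} with index $p>0$ if $F(x,0)=0$ and
$$F(x,gv)\le g^pF(x,v),\qquad x\in M,\ v\ge0,\ g\ge1 .$$
Neither convexity nor monotonicity is required. We can now prove the main
theorem.

\begin{thm}\label{main}
Let $T\ge0$ be a self-adjoint operator on $L^2(m)$ such that $e^{-tT}$
preserves positivity, and let $F$ satisfy the upper scaling condition with
index $p$. Suppose that
\begin{equation}\label{hyp}
\Phi(E_1(V))\le\int_MF(x,V(x))\,m(dx)
\end{equation}
for all bounded functions $V\ge0$ which vanish outside a set of finite
measure. Then for all functions $V\ge0$,
$$\sum_{j\ge1}\Phi(E_j(V))\le256\,e^{8p}\int_MF(x,V(x))\,m(dx).$$
\end{thm}
\begin{proof}
Fix $V$ with $I=\int F(x,V(x))\,m(dx)<\infty$. We may assume that neither $V$
nor $\Phi$ vanishes identically. Let $\delta>0$, and let $\mathcal K$ be a
finite set of consecutive integers such that $z_k=16^k<\Phi(\infty)$ for
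$k\in\mathcal K$. Put
$$\lambda_k=\max\big\{\delta,\ \sup\{\lambda:\Phi(\lambda)\le z_k\}\big\},
\qquad k\in\mathcal K .$$
These numbers are finite and non-decreasing in $k$. By left continuity,
\begin{equation}\label{inverse}
E>\lambda_k\quad\Longleftrightarrow\quad
E>\delta\ \text{ and }\ \Phi(E)>z_k .
\end{equation}

Let $\omega$ be as in Section 4, and choose sets $M_i\uparrow M$ of finite
measure. Define
$$S_i=\{x\in M_i:\ 1/i\le V(x)\le i,\ \ 1/i\le\omega(x)\le i,\ \
F(x,V(x))\le i\},$$
and let $V_i=V\one_{S_i}$ and $\sigma_i(dx)=\one_{S_i}(x)F(x,V(x))\,m(dx)$.
For large $i$ the potential $V_i$ and the measure $\sigma_i$ fulfil the
assumptions of Section 4. If $A\subset S_i$, $g\ge1$ and
$g^p\sigma_i(A)\le z_k$, then by \eqref{hyp} and the scaling condition
$$\Phi(E_1(gV\one_A))\le\int_AF(x,gV(x))\,m(dx)\le g^p\sigma_i(A)\le z_k .$$
By \eqref{inverse} this implies $E_1(gV\one_A)\le\lambda_k$. So the pairs
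$(\lambda_k,z_k)$ are admissible, and Proposition \ref{levels} gives
\begin{equation}\label{trunc}
\sum_{k\in\mathcal K}z_k\,\#\{j:E_j(V_i)>\lambda_k\}\le16\,e^{8p}I .
\end{equation}

Next we remove the truncation. Suppose that $\lambda_k<\lambda<E_j(V)$, and
let $W$ be as in \eqref{minmax}. Since $V_i\uparrow V$ almost everywhere, the
increasing open sets
$$\Big\{f\in W:\ \cE_\lambda(f)<\int V_if^2\,dm\Big\}$$
cover the unit sphere of $W$. By compactness one of them contains it, so
$E_j(V_i)\ge\lambda>\lambda_k$ for large $i$. Therefore \eqref{trunc} holds
with $V$ in place of $V_i$. Using \eqref{inverse}, letting $\delta\to0$ and
enlarging $\mathcal K$, we obtain
$$\sum_{k\in\mathbb Z}16^k\,\#\{j:\Phi(E_j(V))>16^k\}\le16\,e^{8p}I .$$
Finally, $s\le16\sum_{k\in\mathbb Z}16^k\one_{\{s>16^k\}}$ for every
$s\in[0,\infty]$, and the theorem follows.
\end{proof}

For pure powers we obtain the strong form of the theorem of \cite{FLS},
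including the endpoint $q=\infty$.

\begin{cor}\label{sobolev}
Let $p\ge1$, $0<\gamma<p$, $\theta=1-\gamma/p$ and
$q=2p/(p-1)\in(2,\infty]$. The following statements are equivalent.
\begin{itemize}
\item[(i)] There is $C$ such that
$\|f\|_q^2\le C\,\cE(f)^\theta\|f\|_2^{2(1-\theta)}$ for all $f\in\cD$.
\item[(ii)] There is $L$ such that
$\sum_jE_j(V)^\gamma\le L\int V^p\,dm$ for all $V\ge0$.
\end{itemize}
The best constants satisfy $L_1\le L\le256\,e^{8p}L_1$, where
$L_1=\big(\theta^\theta(1-\theta)^{1-\theta}C\big)^p$.
\end{cor}
\begin{proof}
The bound $E_1(V)^\gamma\le L_1\|V\|_p^p$ holds for all $V$ if and only if
$\int Vf^2dm\le\cE_\lambda(f)$ whenever $L_1\|V\|_p^p\le\lambda^\gamma$. By
the duality of $L^p$ and $L^{q/2}$ this amounts to
$$\|f\|_q^2\le L_1^{1/p}\,\lambda^{\theta-1}\cE_\lambda(f),\qquad
f\in\cD,\ \lambda>0 .$$
Taking the infimum over $\lambda$ we get (i), with the stated relation between
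$C$ and $L_1$. Thus (ii) implies (i), and the converse follows from Theorem
\ref{main}.
\end{proof}

The freedom in the choice of $\Phi$ and $F$ is useful at logarithmic
endpoints.

\begin{exmp}
Let $T=-\Delta$ on $\R^2$, where the Cwikel--Lieb--Rozenblum bound fails. We
claim that
\begin{equation}\label{plane}
\sum_{j:\,E_j(V)>0}\frac1{\log(e+1/E_j(V))}\le c\int_{\R^2}V\log(e+V)\,dx .
\end{equation}
Sums of this type were bounded by Kova\v{r}\'{\i}k, Vugalter and Weidl
\cite{KVW} in terms of norms which depend on a choice of the origin.

The function $F(v)=v\log(e+v)$ has upper scaling with $p=2$, so it suffices to
prove \eqref{plane} for $j=1$ and bounded $V$. Let $I=\int F(V)\,dx$. By
Trudinger's inequality \cite{O} there is $b>0$ such that
$\int(e^{bf^2}-1)\,dx\le1$ whenever $\cE_1(f)\le1$. For such $f$, Young's
inequality $st\le s\log(1+s)+e^t-1$ with $s=4V/b$ and $t=bf^2$ gives
$$\int Vf^2\,dx\le\frac1b\int V\log(1+4V/b)\,dx+\frac14\le\frac12,$$
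provided $I$ does not exceed some absolute constant $I_0$. That is,
$\|\sqrt V(T+1)^{-1}\sqrt V\|\le1/2$. For $\lambda<1$ the operator
$\sqrt V[(T+\lambda)^{-1}-(T+1)^{-1}]\sqrt V$ is non-negative, with trace
$\frac1{4\pi}\log(1/\lambda)\int V\,dx$. Hence $E_1(V)\le e^{-2\pi/I}$, and
the first term in \eqref{plane} is at most $I/(2\pi)$. If $I>I_0$, that term
is at most $1\le I/I_0$.
\end{exmp}

\begin{rem}
As in \cite{FLS}, the conclusion passes to dominated semigroups, in particular
to magnetic Schr\"odinger operators. Let $T$ satisfy the assumptions of
Theorem \ref{main}, and let $\tilde T\ge0$ be self-adjoint on the complex
space $L^2(m)$ with $|e^{-t\tilde T}f|\le e^{-tT}|f|$. Construct
$\tilde P^\lambda_t$ from $\tilde T$ with the same $J$. By the Trotter formula
and the limit used in Lemma \ref{markov}, we have
$|\tilde P^\lambda_tf|\le P^\lambda_t|f|$. Comparing Hilbert--Schmidt norms at
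time $t/2$ we get $\tr\tilde P^\lambda_t\le\tr P^\lambda_t$. So \eqref{count},
and with it the bound of Theorem \ref{main}, holds for the eigenvalues of
$\tilde T-V$.
\end{rem}

We close by showing that positivity cannot simply be dropped.

\begin{exmp}\label{nopos}
Let $M$ consist of two copies of $\{-1,1\}^n$, each with the uniform
probability measure, and write the functions on $M$ as pairs $(f,h)$. Divide
the Walsh functions into groups numbered $k=0,\dots,n-1$, of sizes $n_0=2$ and
$n_k=2^k$ for $k\ge1$. Let $D$ multiply the $k$-th group by $2^k$, and
consider the form
$$(f,h)\mapsto\|f\|_2^2+4^n\|h-Df\|_2^2 .$$
For $x$ in the first copy,
$$u^\lambda(x,x)=\sum_{k=0}^{n-1}n_k
\Big(1+\lambda+4^k\frac{4^n\lambda}{4^n+\lambda}\Big)^{-1}
\le\frac c{\sqrt\lambda},$$
with an absolute constant $c$, as one sees by treating $\lambda\le4^n$ and
$\lambda>4^n$ separately. Hence \eqref{hyp} holds with
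$\Phi(\lambda)=\sqrt\lambda$ and $p=1$, where $F(x,v)=cv$ on the first copy
and $F(x,v)=\infty$, $v>0$, on the second.

Let $V=3$ on the first copy and $V=0$ on the second. The operator $T-V$ splits
into $2\times2$ blocks, one for each Walsh function. The test vector $(1,2^k)$
shows that each block of the $k$-th group has an eigenvalue not exceeding
$-2/(1+4^k)\le-4^{-k}$. Therefore $\sum_j\sqrt{E_j(V)}\ge n$, while
$\int F(x,V)\,dm=3c$ does not depend on $n$.
\end{exmp}

\end{document}
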